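\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Fbar}{\overline{\mathbf{F}}_p}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Lat}{\mathsf{Lat}_k}
\newcommand{\cris}{\mathrm{cris}}
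\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\oT}{\overline{T}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand\labelenumi{(\roman{enumi})}

\begin{document}

\title[Weil cohomology with coefficients in $\F_p$]
{Weil cohomology theories with coefficients in $\F_p$ for varieties in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For smooth projective varieties over an algebraically closed field of
characteristic $p$ we construct a canonical Weil cohomology with coefficients
in the prime field $\F_p$ which has the $\ell$-adic Betti numbers. By an
argument of Serre there is no such theory over $\Z_p$. Ours is the reduction of
a theory over the ring obtained from $\Z_p$ by adjoining a compatible system of
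roots of $p$.

We also determine which finitely generated rings, and which complete noetherian
local rings of positive residue characteristic, are coefficient rings of a Weil
cohomology. In particular $\Z/N$ is one if and only if $p^2\nmid N$.
\end{abstract}

\maketitle
\tableofcontents

In characteristic zero, singular cohomology modulo torsion provides a Weil
cohomology with coefficients in any ring. Over an algebraically closed field $k$
of characteristic $p$ the coefficients cannot be chosen freely. Serre observed
that the endomorphisms of a supersingular elliptic curve span a quaternion
algebra which acts on no two-dimensional vector space over $\R$ or $\Q_p$, so
that these fields are excluded (see \cite{Groth}). Abelian varieties of higher
dimension exclude all finite extensions of $\Q_p$, and hence all number fields.

For a prime $\ell\neq p$, \'etale cohomology modulo torsion is a Weil cohomology
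over $\Z_\ell$, and its reduction is one over $\F_\ell$. At the prime $p$ the
known theories are of two kinds. \'Etale cohomology has coefficients in $\Z_p$ or
$\F_p$, but it sees only slope zero and fails Poincar\'e duality. Crystalline,
de Rham and Hodge cohomology satisfy duality, but their coefficient rings are
$W(k)$ and $k$, and the last two have no form over any finite field
(Remark \ref{rem:noform}).

This leaves the question whether there is a Weil cohomology with coefficients in
$\F_p$, or in any finite field of characteristic $p$. Serre's argument does not
decide it, because the maximal order of the quaternion algebra does act on
$\F_p^2$, through its residue field $\F_{p^2}$. To our knowledge no such theory
has been constructed, nor has one been ruled out.

In the first part of this paper we answer the question affirmatively. Let
$\cO=\bigcup_n\Z_p[p^{1/n}]$. This is a valuation ring with value group $\Q$ and
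residue field $\F_p$.

\begin{theorem*}{\rm (Theorem \ref{thm:main}, Corollary \ref{cor:Fp},
Proposition \ref{prop:etale})}
On smooth projective $k$-varieties there is a canonical Weil cohomology
$H^*_{\cO}$ with coefficients in $\cO$, which becomes isomorphic to crystalline
cohomology over the field $W(k)[1/p]\otimes_{\Z_p}\cO$. Its reduction
$H^*_{\F_p}$ is a Weil cohomology with coefficients in $\F_p$, and has the
following properties:
\begin{enumerate}
\item The dimension of $H^i_{\F_p}(X)$ is the $i$-th $\ell$-adic Betti number
of $X$.
\item If $X$ is defined over a finite field, the characteristic polynomial of
the Frobenius endomorphism on $H^i_{\F_p}(X)$ is the reduction modulo $p$ of the
one on $H^i_{\et}(X,\Q_\ell)$.
\item The space $(H^i_{\et}(X,\Z_p)/\mathrm{torsion})\otimes\F_p$ is a functorial
direct summand of $H^i_{\F_p}(X)$.
\end{enumerate}
\end{theorem*}

The construction has two steps. Once the roots of $p$ are adjoined, Frobenius
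can be divided by $p^\lambda$ on the part of slope $\lambda$, and its fixed
vectors descend rational crystalline cohomology to $\cO[1/p]$. This step is a
direct consequence of the Dieudonn\'e--Manin classification. The difficulty is
integral: the crystalline lattice is not stable under the divided Frobenius, so
it does not descend. It has to be replaced by a lattice that does, for all
varieties at once, without losing cycle classes, duality or the K\"unneth
formula. In the second step we show that there is exactly one $\cO$-lattice on
whose reduction the crystalline lattice induces a semistable filtration of degree
zero. Semistability makes this lattice functorial, and the tensor product theorem
of Faltings and Totaro makes it compatible with products.

\begin{remark*}
Improving a lattice until its reduction is semistable goes back to Langton
\cite{Langton}, and van der Put--Voskuil \cite{PV} relate semistable reduction of
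flags to the Bruhat--Tits building. The position of crystals in the building is
studied by Cornut--Nicole \cite{CN}. Tensor product theorems for spaces and
isocrystals with a norm are proved by Cornut \cite{Cornut} and Chen--Tong
\cite{CT}. These are the closest antecedents of \S\,\ref{sec:balanced}. On
coefficients of Weil cohomologies, see also Milne \cite{Milne} for number fields,
and Ayoub \cite{Ayoub} for general rings in which $p$ is invertible.
\end{remark*}

The ring $\cO$ is not noetherian. In the second part we show that this is
unavoidable, and obtain a classification.

\begin{theorem*}{\rm (Theorems \ref{thm:local}, \ref{thm:fg})}
\begin{enumerate}
\item A complete noetherian local ring $\Lambda$ with residue field of positive
characteristic is the coefficient ring of a Weil cohomology if and only if $p$ is
invertible in $\Lambda$, or $p=0$ in $\Lambda$, or the residue field contains
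$\Fbar$.
\item A non-zero finitely generated ring is the coefficient ring of a Weil
cohomology if and only if its characteristic is positive and not divisible
by $p^2$.
\end{enumerate}
\end{theorem*}

The negative assertions come from an integral version of Serre's argument, and
need no assumption on Betti numbers. The positive ones use the first theorem,
together with a theory over $W(\Fbar)$ for arbitrary $k$, which is constructed in
Appendix \ref{app}.

\subsection*{Conventions}
The field $k$ is algebraically closed of characteristic $p>0$, and $\Fbar$ is the
algebraic closure of $\F_p$ in $k$. We write $W=W(k)$ and $K=W[1/p]$, with
Frobenius automorphism $\sigma$. Varieties are smooth, projective and connected.
Coefficient rings are commutative and non-zero. Tensor functors are additive and
symmetric monoidal. A lattice over a valuation ring is the span of a basis of a
vector space over its fraction field.

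Let $E_n=\Q_p[x]/(x^n-p)$ and write $p^{1/n}$ for the class of $x$. The relations
$(p^{1/mn})^m=p^{1/n}$ define a field $E=\bigcup_nE_n$, with elements $p^a$ for
all $a\in\Q$ and valuation ring $\cO$. By Eisenstein's criterion
$K_n=K\otimes_{\Q_p}E_n$ and $K_\infty=K\otimes_{\Q_p}E$ are fields. The
valuation ring of $K_\infty$ is $\cW=W\otimes_{\Z_p}\cO$, its residue field is
$k$, and we normalise the valuation by $v(p)=1$. We extend $\sigma$ to $K_\infty$
by the identity on $E$, so that its fixed field is $E$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction over a totally ramified extension of $\Z_p$}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first reduce the construction to that of a tensor functor on lattices in
isocrystals. We then define this functor, first rationally and then integrally.

\subsection{Weil cohomologies and lattices in isocrystals}

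We use the usual axioms (compare \cite{Kleiman}), with a ring in place of a field
of characteristic zero and with the Tate twist trivialised.

\begin{definition}\label{def:weil}
A \emph{Weil cohomology} with coefficients in $\Lambda$ is a contravariant
functor $X\mapsto H^*(X)$ from varieties to graded commutative
$\Lambda$-algebras, together with linear maps
$\tr_X\colon H^{2\dim X}(X)\to\Lambda$ and additive maps
$\cl\colon\CH^r(X)\to H^{2r}(X)$, subject to the following conditions.
\begin{itemize}
\item[(W1)] Each $H^i(X)$ is finite projective, $H^i(X)=0$ unless
$0\leqslant i\leqslant2\dim X$, and $H^0(X)=\Lambda$.
\item[(W2)] The map $H^*(X)\otimes_\Lambda H^*(Y)\to H^*(X\times Y)$ is an
isomorphism.
\item[(W3)] The maps $\tr_X$ are isomorphisms, $\tr_{\Spec k}$ is the identity,
and $\tr_{X\times Y}=\tr_X\otimes\tr_Y$. The pairing $(x,y)\mapsto\tr_X(xy)$
between $H^i(X)$ and $H^{2\dim X-i}(X)$ is perfect.
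\item[(W4)] The map $\cl$ is a ring homomorphism and commutes with pull-backs.
For $f\colon X\to Y$, a cycle $z$ of dimension $s$ on $X$ and $y\in H^{2s}(Y)$,
we have $\tr_Y(\cl(f_*z)\,y)=\tr_X(\cl(z)\,f^*y)$.
\end{itemize}
\end{definition}

The axioms are preserved by extension of scalars along any homomorphism of
coefficient rings. Theories over $\Lambda_1$ and $\Lambda_2$ combine to a theory
over $\Lambda_1\times\Lambda_2$.

An \emph{isocrystal} is a finite-dimensional $K$-vector space $N$ with a
$\sigma$-linear bijection $F$.

\begin{definition}
Let $\Lat$ be the category of pairs $(N,M)$, where $N$ is an isocrystal and
$M\subset N$ is a $W$-lattice, which need not be stable under $F$. A morphism
$(N,M)\to(N',M')$ is a morphism of isocrystals which maps $M$ into $M'$. We often
denote the pair by $M$. For $r\in\Z$ let $\one(-r)$ be the lattice $W$ in the
isocrystal $(K,p^r\sigma)$.
\end{definition}

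The category $\Lat$ has tensor products and duals, computed on the underlying
modules, and its unit object is $\one=\one(0)$.

We use the following standard facts. The modules
\[
M^i(X)=H^i_{\cris}(X/W)/\mathrm{torsion}
\]
form a Weil cohomology with coefficients in $W$. Finiteness, the K\"unneth
formula and duality are due to Berthelot \cite{Berthelot}. The last two hold for
the perfect complexes $R\Gamma_{\cris}(X/W)$, and so they hold for cohomology
modulo torsion, as $W$ is a principal ideal domain. Cycle classes satisfying (W4)
are constructed in \cite{GM}, and they are integral by \cite[Ch.\,II]{Gros}. The
crystalline Frobenius $F$ makes $M^i(X)$ an object of $\Lat$. It is functorial
and multiplicative, and it satisfies
\begin{equation}\label{eq:frob}
F(\cl z)=p^r\cl z\quad(z\in\CH^r(X)),\qquad
\tr_X(Fx)=p^{\dim X}\sigma(\tr_Xx).
\end{equation}

\begin{lemma}\label{lem:transport}
Let $\Phi$ be a tensor functor from $\Lat$ to finite free $\Lambda$-modules, and
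fix a basis of the invertible module $\Phi(\one(-1))$. Then
$H^i(X)=\Phi(M^i(X))$ is a Weil cohomology with coefficients in $\Lambda$.
\end{lemma}

\begin{proof}
Let $d=\dim X$. Pull-backs, the unit $\one\to M^0(X)$ and the products
$M^i(X)\otimes M^j(X)\to M^{i+j}(X)$ are morphisms of $\Lat$. By \eqref{eq:frob},
so are
\[
\cl(z)\colon\one(-r)\to M^{2r}(X),\qquad \tr_X\colon M^{2d}(X)\to\one(-d).
\]
The chosen basis identifies every $\Phi(\one(-r))$ with $\Lambda$, compatibly
with tensor products. Applying $\Phi$ therefore produces all the data of
Definition \ref{def:weil}.

Every identity required there is an equality between morphisms of $\Lat$ that are
built from these by sums, compositions, tensor products and symmetries. Such
equalities are preserved by $\Phi$. The unit, the trace and the K\"unneth map are
isomorphisms in $\Lat$, so their images are isomorphisms. Finally, the pairing
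induces an isomorphism $M^i(X)\cong M^{2d-i}(X)^\vee\otimes\one(-d)$ in $\Lat$.
Since a tensor functor preserves duals, the pairing on $H^*(X)$ is perfect.
\end{proof}

\subsection{Descent of isocrystals}

For an isocrystal $N$ we extend $F$ to a $\sigma$-linear map of
$N\otimes_KK_\infty$, and we define an $E$-vector space, functorial in $N$, by
\[
V(N)=\sum_{\lambda\in\Q}\{x\in N\otimes_KK_\infty : Fx=p^\lambda x\}.
\]

\begin{lemma}\label{lem:rational}
The map $V(N)\otimes_EK_\infty\to N\otimes_KK_\infty$ is an isomorphism, and
$V(N\otimes N')=V(N)\otimes_EV(N')$.
\end{lemma}

\begin{proof}
We claim that $N\otimes_KK_\infty$ has a basis $(e_i)$ with
$Fe_i=p^{\lambda_i}e_i$ and $\lambda_i\in\Q$. By the Dieudonn\'e--Manin
classification \cite{Manin} we may assume that $N$ has a basis of vectors $x$
with $F^bx=p^ax$, for fixed integers $a$ and $b\geqslant1$. Put
$\varphi=p^{-a/b}F$. The fixed space of $\varphi^b$ is the span of this basis over
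the field $K_\infty^{\sigma^b}=W(\F_{p^b})\otimes_{\Z_p}E$, which is cyclic of
degree $b$ over $E$. On this fixed space $\varphi$ defines a semilinear action of
the Galois group. By Galois descent there is a basis fixed by $\varphi$, which
proves the claim.

A vector $\sum a_ie_i$ satisfies $Fx=p^\lambda x$ if and only if
$\sigma(a_i)p^{\lambda_i}=a_ip^\lambda$ for all $i$. As $\sigma$ preserves
valuations, this means that $a_i=0$ when $\lambda_i\neq\lambda$, and $a_i\in E$
when $\lambda_i=\lambda$. Hence $V(N)=\bigoplus_iEe_i$ for every such basis. Both
assertions follow, because the tensor product of two such bases is again one.
\end{proof}

\subsection{Balanced lattices}\label{sec:balanced}

In this subsection we attach to a $\cW$-lattice in $V\otimes_EK_\infty$ an
$\cO$-lattice in $V$.

A \emph{filtration} of a finite-dimensional $k$-vector space $P$ is a family of
subspaces of the form $\Fil^aP=\langle x_i: c_i\geqslant a\rangle$, $a\in\Q$, for
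some basis $(x_i)$ and some rational numbers $c_i$. The multiset of the
\emph{weights} $c_i$ depends only on the filtration, and we put
$\deg P=\sum_ic_i$. Subspaces and quotients carry induced filtrations. The tensor
product of two filtered spaces is filtered by giving $x_i\otimes x'_j$ the weight
$c_i+c'_j$. We need two elementary facts.
\begin{itemize}
\item[(a)] For a subspace $Q\subset P$ we have $\deg P=\deg Q+\deg P/Q$.
\item[(b)] If $g\colon P\to P'$ is injective and
$g(\Fil^aP)\subset\Fil^{a+s}P'$ for all $a$, then the subspace $g(P)\subset P'$
satisfies $\deg g(P)\geqslant\deg P+s\dim P$.
\end{itemize}
Both follow from the fact that $\dim\Fil^a$ is the number of weights
$\geqslant a$.

\begin{definition}
Let $P_0$ be a finite-dimensional $\F_p$-vector space with a filtration of
$P_0\otimes k$. For an $\F_p$-subspace $U\subset P_0$ put
$\deg U=\deg(U\otimes k)$. We call $P_0$ \emph{semistable of degree zero} if
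$\deg P_0=0$ and $\deg U\leqslant0$ for all such $U$.
\end{definition}

The next statement is the tensor product theorem of Faltings and Totaro
\cite{Faltings,Totaro}, applied to the separable extension $k/\F_p$.

\begin{theorem}[{\cite[Thm.\,1.2.1]{DOR}}]\label{thm:FT}
If $P_0$ and $P_0'$ are semistable of degree zero, then so is
$P_0\otimes_{\F_p}P_0'$.
\end{theorem}

Now let $V$ be a finite-dimensional $E$-vector space and let
$\cM\subset V\otimes_EK_\infty$ be a $\cW$-lattice. For an $\cO$-lattice
$T\subset V$ put $T_{\cW}=T\otimes_{\cO}\cW$ and $\oT=T\otimes_{\cO}\F_p$, and
define
\[
\Fil^a(\oT\otimes k)=\text{image of }\ T_{\cW}\cap p^a\cM\longrightarrow
T_{\cW}\otimes_{\cW}k=\oT\otimes k .
\]
By the theorem on elementary divisors over the valuation ring $\cW$, there are a
basis $(t_i)$ and rational numbers $c_i$ such that
\begin{equation}\label{eq:adapted}
T_{\cW}=\bigoplus_i\cW\,t_i,\qquad \cM=\bigoplus_i\cW\,p^{-c_i}t_i .
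\end{equation}
For any such basis we have
$T_{\cW}\cap p^a\cM=\bigoplus_i\cW\,p^{\max(0,a-c_i)}t_i$. So $\Fil^\bullet$ is
the filtration which gives the weight $c_i$ to the reduction $\bar t_i$ of $t_i$.

\begin{definition}
The lattice $T$ is \emph{balanced} for $\cM$ if $\oT$, with this filtration, is
semistable of degree zero.
\end{definition}

\begin{proposition}\label{prop:exist}
For every pair $(V,\cM)$ there exists a balanced lattice.
\end{proposition}

\begin{proof}
For an $\cO$-lattice $T$ let $q(T)=\sum_ic_i^2$ be the sum of the squares of the
weights. We minimise $q$ over a suitable class of lattices.

We may assume that $d=\dim V\geqslant1$. Choose a basis of $V$ and a basis of
$\cM$, and take $n$ such that the matrix relating them has entries in $K_n$. Let
$V_n$ be the $E_n$-span of the first basis, and let $R$ be the valuation ring of
$K_n$. Then $\cM$ is generated by an $R$-lattice $\cM_n$ in $V_n\otimes_{E_n}K_n$.
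For an ordered basis $e=(e_1,\dots,e_d)$ of $V_n$ and for $r\in\Q^d$, put
\[
T(e,r)=\bigoplus_i\cO\,p^{-r_i}e_i .
\]
We call these lattices \emph{admissible}. Multiplying the $e_i$ by powers of
$p^{1/n}$ and reordering them, we can write every admissible lattice with
\begin{equation}\label{eq:normal}
1/n>r_1\geqslant r_2\geqslant\dots\geqslant r_d\geqslant0 .
\end{equation}
Such an $r$ lies in the closed polyhedron
\[
\Delta=\{r\in\R^d: r_1\geqslant r_2\geqslant\dots\geqslant r_d\geqslant r_1-1/n\}.
\]

\smallskip\noindent\textbf{Claim 1.}
For every $e$ there is $m\in\frac1n\Z^d$ such that
$q(T(e,r))=\sum_i(m_i-r_i)^2$ for all $r\in\Delta\cap\Q^d$.

\smallskip
Let $I\subset\GL_d(R)$ be the Iwahori subgroup of matrices that are upper
triangular modulo $p^{1/n}$. By the Iwahori--Bruhat decomposition, every element
of $\GL_d(K_n)$ lies in $I\,\delta\,\GL_d(R)$ for some diagonal matrix $\delta$
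of integral powers of $p^{1/n}$. So there are $g=(g_{ij})\in I$ and
$m\in\frac1n\Z^d$ such that the vectors $e'_j=\sum_ig_{ij}e_i$ satisfy
$\cM_n=\bigoplus_jR\,p^{-m_j}e'_j$. For $r\in\Delta\cap\Q^d$ put
\begin{equation}\label{eq:tj}
t_j=p^{-r_j}e'_j=\sum_i\bigl(g_{ij}\,p^{r_i-r_j}\bigr)\,p^{-r_i}e_i .
\end{equation}
The coefficients lie in $\cW$. Indeed $r_i\geqslant r_j$ if $i\leqslant j$, and
$v(g_{ij})\geqslant1/n\geqslant r_j-r_i$ if $i>j$. Their determinant is the unit
$\det g$. Hence $(t_j)$ is a basis of $T(e,r)_{\cW}$, and it satisfies
\eqref{eq:adapted} with $c_j=m_j-r_j$. This proves Claim 1.

\smallskip\noindent\textbf{Claim 2.}
The function $q$ attains a minimum on the set of admissible lattices.

\smallskip
Fix $e$, take $m$ as in Claim 1, and let $r$ be the point of $\Delta$ nearest to
$m$. Then $r$ is the orthogonal projection of $m$ to the affine subspace cut out
by those defining inequalities of $\Delta$ that are equalities at $r$. These
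equalities divide the indices into blocks. On each block they say that
$r_i=x+\gamma_i$, with one free parameter $x$ and constants
$\gamma_i\in\frac1n\Z$. At the projection, $x$ is the average of the
$m_i-\gamma_i$ over the block. Therefore $r\in\frac1{n\cdot d!}\Z^d$.

So the minimum of $q(T(e,\cdot))$ on $\Delta\cap\Q^d$ exists, and it belongs to
the well-ordered set $(n\cdot d!)^{-2}\,\Z_{\geqslant0}$, which does not depend
on $e$. Claim 2 follows.

\smallskip\noindent\textbf{Claim 3.}
An admissible lattice $T$ at which this minimum is attained is balanced.

\smallskip
Write $T=T(e,r)$ with $r$ as in \eqref{eq:normal}, and let $\bar e_i\in\oT$ be
the reduction of $p^{-r_i}e_i$. For each value $\rho$ taken by the $r_i$, put
$\oT_\rho=\langle\bar e_i:r_i=\rho\rangle$. Because $r_1-r_d<1/n$, the
coefficient in \eqref{eq:tj} has positive valuation unless $i\leqslant j$ and
$r_i=r_j$. Thus
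\begin{equation}\label{eq:triangular}
\bar t_j=\sum_{i\leqslant j,\ r_i=r_j}\bar g_{ij}\,\bar e_i ,
\qquad \bar g_{jj}\neq0 .
\end{equation}
In particular $\oT\otimes k=\bigoplus_\rho\oT_\rho\otimes k$ is a direct sum of
filtered spaces.

Let $U\subset\oT_\rho$ be an $\F_p$-subspace. We may change the vectors $e_i$
with $r_i=\rho$ by an invertible matrix over $\Z_p$, since this alters neither
$T$ nor $\oT_\rho$. So we may assume that $U$ is spanned by the $\bar e_i$ with
$i\in J$, where $J$ is an initial segment of $\{i:r_i=\rho\}$. Choose $g$ and $m$
as in Claim 1 for this new basis. By \eqref{eq:triangular} the $\bar t_j$ with
$j\in J$ span $U\otimes k$, so that $\deg U=\sum_{j\in J}(m_j-r_j)$.

Let $1_J\in\Q^d$ be the indicator vector of $J$. For small rational
$\varepsilon>0$ the point $r+\varepsilon1_J$ lies in $\Delta$, and Claim 1 gives
\[
0\leqslant q\bigl(T(e,r+\varepsilon1_J)\bigr)-q(T)
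=-2\varepsilon\deg U+\varepsilon^2\dim U .
\]
Hence $\deg U\leqslant0$. If $U=\oT_\rho$, then small negative $\varepsilon$ are
allowed as well, so $\deg\oT_\rho=0$. Summing over $\rho$ gives $\deg\oT=0$.

Finally let $U\subset\oT$ be any $\F_p$-subspace. Number the summands $\oT_\rho$
as $P_1,P_2,\dots$, and put $U_l=U\cap(P_1\oplus\dots\oplus P_l)$. The projection
to $P_l$ induces an injection $U_l/U_{l-1}\to P_l$ which respects the
filtrations. By (a) and (b), $\deg U$ is at most the sum of the degrees of the
images of these injections. We have just seen that each of them is
$\leqslant0$. So $T$ is balanced.
\end{proof}

\begin{proposition}\label{prop:functorial}
Let $T$ and $T'$ be balanced lattices for $(V,\cM)$ and $(V',\cM')$. Let
$f\colon V\to V'$ be an $E$-linear map with $f(\cM)\subset\cM'$. Then
$f(T)\subset T'$. In particular, the balanced lattice is unique.
\end{proposition}

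\begin{proof}
We may assume that $f\neq0$. There is $s\in\Q$ such that $g=p^sf$ maps $T$ into
$T'$ and has non-zero reduction $\bar g\colon\oT\to\oT{}'$. We have to show that
$s\leqslant0$.

The map $g$ sends $T_{\cW}\cap p^a\cM$ into $T'_{\cW}\cap p^{a+s}\cM'$, so
$\bar g$ sends $\Fil^a$ into $\Fil^{a+s}$. The kernel $U$ and the image $U'$ of
$\bar g$ are $\F_p$-subspaces. By (a), (b) and semistability,
\[
0\geqslant\deg U'\geqslant(\deg\oT-\deg U)+s\dim U'\geqslant s\dim U' .
\]
Since $U'\neq0$, we obtain $s\leqslant0$. Uniqueness is the case
$f=\mathrm{id}$.
\end{proof}

\begin{proposition}\label{prop:tensor}
If $T$ and $T'$ are balanced for $\cM$ and $\cM'$, then $T\otimes_{\cO}T'$ is
balanced for $\cM\otimes_{\cW}\cM'$.
\end{proposition}

\begin{proof}
Take bases $(t_i)$ and $(t'_j)$ as in \eqref{eq:adapted}, with weights $c_i$ and
$c'_j$. Then $(t_i\otimes t'_j)$ is such a basis for the tensor products, with
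weights $c_i+c'_j$. So the filtration on the reduction of $T\otimes T'$ is the
tensor product filtration, and Theorem \ref{thm:FT} applies.
\end{proof}

\subsection{Cohomology with coefficients in $\cO$ and in $\F_p$}

\begin{construction}\label{con:T}
Let $(N,M)$ be an object of $\Lat$. By Lemma \ref{lem:rational},
$M\otimes_W\cW$ is a $\cW$-lattice in $V(N)\otimes_EK_\infty$. We denote its
balanced lattice by $T(M)\subset V(N)$. For a variety $X$ we put
\[
H^i_{\cO}(X)=T(M^i(X)),\qquad H^i_{\F_p}(X)=H^i_{\cO}(X)\otimes_{\cO}\F_p .
\]
\end{construction}

No choice enters this definition.

\begin{theorem}\label{thm:main}
The functor $H^*_{\cO}$ is a Weil cohomology with coefficients in $\cO$. There is
a functorial isomorphism
\[
H^*_{\cO}(X)\otimes_{\cO}K_\infty\cong H^*_{\cris}(X/W)\otimes_WK_\infty
\]
which is compatible with products, traces and cycle classes.
\end{theorem}

\begin{proof}
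By Proposition \ref{prop:functorial}, $T$ is a subfunctor of the additive functor
$(N,M)\mapsto V(N)$. The lattice $T(\one(-r))$ is $\cO\subset E$, since its only
weight is $0$. By Proposition \ref{prop:tensor} and uniqueness, the equality
$V(N\otimes N')=V(N)\otimes V(N')$ restricts to
$T(M\otimes M')=T(M)\otimes T(M')$. Compatibility with associativity and symmetry
is inherited from $V$. Thus $T$ is a tensor functor, and Lemma
\ref{lem:transport} applies with the basis $1$ of $T(\one(-1))$.

The isomorphism $T(M)\otimes_{\cO}K_\infty\cong M\otimes_WK_\infty$ of Lemma
\ref{lem:rational} is an isomorphism of tensor functors which respects this
basis. This gives the second assertion.
\end{proof}

\begin{corollary}\label{cor:Fp}
The functor $H^*_{\F_p}$ is a Weil cohomology with coefficients in $\F_p$.
\begin{enumerate}
\item For $\ell\neq p$ we have
$\dim H^i_{\F_p}(X)=\dim H^i_{\et}(X,\Q_\ell)$.
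\item For $u\in\CH^{\dim X}(X\times X)$, the polynomial
$\det(1-tu\mid M^i(X))$ lies in $\Z_p[t]$, and its reduction modulo $p$ is
$\det(1-tu\mid H^i_{\F_p}(X))$.
\item If $X$ is defined over a finite field and $u$ is its Frobenius
endomorphism, then $\det(1-tu\mid H^i_{\F_p}(X))$ is the reduction of
$\det(1-tu\mid H^i_{\et}(X,\Q_\ell))\in\Z[t]$.
\end{enumerate}
\end{corollary}

\begin{proof}
The axioms are preserved by the extension of scalars $\cO\to\F_p$. By Theorem
\ref{thm:main} the free modules $H^i_{\cO}(X)$ and $M^i(X)$ have the same rank,
and $u$ has the same characteristic polynomial on both. Its coefficients lie in
$\cO\cap W=\Z_p$, which proves (ii). Assertions (i) and (iii) follow, since
crystalline and $\ell$-adic cohomology have the same Betti numbers and the same
characteristic polynomials of Frobenius, by Katz--Messing \cite{KM}.
\end{proof}

\subsection{Further properties}

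We compare the new theory with the classical theories at $p$, and compute it in
the case considered by Serre.

\begin{proposition}\label{prop:etale}
The module $(H^i_{\et}(X,\Z_p)/\mathrm{torsion})\otimes_{\Z_p}\cO$ is a functorial
direct summand of $H^i_{\cO}(X)$. The same holds with $\F_p$ in place of $\cO$.
\end{proposition}

\begin{proof}
The lattice $M=M^i(X)$ is stable under $F$. So it has a functorial Fitting
decomposition $M=M'\oplus M''$, where $F$ is bijective on $M'$ and topologically
nilpotent on $M''$. As $k$ is algebraically closed,
$M'=M^{F=1}\otimes_{\Z_p}\one$ in $\Lat$. Hence
$T(M)=(M^{F=1}\otimes_{\Z_p}\cO)\oplus T(M'')$.

By \cite[II.5]{Illusie}, $H^i_{\et}(X,\Z_p)$ is the kernel of $1-F$ on
$H^i_{\cris}(X/W)$, and $1-F$ is surjective on every finitely generated
$W$-module with a $\sigma$-linear endomorphism $F$. Applying the latter to the
torsion submodule gives $M^{F=1}=H^i_{\et}(X,\Z_p)/\mathrm{torsion}$.
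\end{proof}

\begin{example}
Let $S$ be a supersingular elliptic curve. Then $M=M^1(S)$ has a basis $x,y$ with
$Fx=y$ and $Fy=px$. Consider the $\cO$-lattice
\[
T=\{a\,p^{1/4}x+\sigma(a)\,p^{-1/4}y\ :\ a\in W(\F_{p^2})\otimes_{\Z_p}\cO\},
\]
on which $F=p^{1/2}$. The basis $t_1=p^{1/4}x$, $t_2=p^{-1/4}y$ satisfies
\eqref{eq:adapted} with weights $1/4$ and $-1/4$. The space $\oT$ consists of the
vectors $a\bar t_1+a^p\bar t_2$ with $a\in\F_{p^2}$. So the line $k\bar t_1$ is
not defined over $\F_p$, and every $\F_p$-line has degree $-1/4$. Thus
$T=H^1_{\cO}(S)$.

The uniformiser $x\mapsto y$, $y\mapsto px$ of the quaternion order acts on $T$
as $p^{1/2}$ times an automorphism. So this order acts on $H^1_{\F_p}(S)$ through
its residue field $\F_{p^2}$.
\end{example}

\begin{remark}\label{rem:noform}
Neither Hodge nor de Rham cohomology is obtained by extension of scalars from a
functor to vector spaces over a finite field. Indeed, each line $t$ in the Lie
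algebra of $S\times S$ is tangent to a subgroup $G_t\cong\alpha_p$. Consider
pull-back along $S\times S\to(S\times S)/G_t$. Its image in
$H^0(S\times S,\Omega^1)$ is the annihilator of $t$. Its image in
$H^1_{\mathrm{dR}}(S\times S)$ is the kernel of the map to the Dieudonn\'e module
of $G_t$. In both cases infinitely many different subspaces occur, whereas a
finite vector space has only finitely many. In particular $H^*_{\F_p}\otimes k$
is isomorphic to neither of these theories.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The case of noetherian coefficients}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

One may ask whether $H^*_{\F_p}$, or some other theory over a finite field of
characteristic $p$, lifts to a noetherian local ring in which $p\neq0$. In this
section we show that it never does, and we deduce the classification stated in
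the introduction.

\subsection{Abelian varieties with large endomorphism rings}

Recall from \cite[\S\,14]{Reiner} the structure of the maximal order $\cO_D$ in a
central division algebra $D$ of degree $h$ over $\Q_p$. It is generated by a copy
of $W(\F_{p^h})$ and an element $\Pi$ such that
\begin{equation}\label{eq:order}
\Pi^h=p,\qquad \Pi a=\tau(a)\Pi\quad(a\in W(\F_{p^h})),
\end{equation}
where $\tau$ generates the Galois group of $W(\F_{p^h})$ over $\Z_p$.

\begin{lemma}\label{lem:HT}
For every $h\geqslant3$ there are an abelian variety $A$ of dimension $h$ over
$k$ and a subring $B\subset\End(A)$ such that
$B\otimes\Z_p\cong\cO_{D_1}\times\cO_{D_2}$, where $D_1$ and $D_2$ are central
division algebras of degree $h$ over $\Q_p$.
\end{lemma}

\begin{proof}
Let $\pi$ be a root of $x^2+px+p^h$. It generates an imaginary quadratic field
and is a Weil $p^h$-number. The roots of this polynomial have the distinct
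$p$-adic valuations $1$ and $h-1$, so $p$ splits in $\Q(\pi)$.

By Honda--Tate theory \cite{Tate}, $\pi$ is the Frobenius of a simple abelian
variety $A_0$ over $\F_{p^h}$. Its endomorphism algebra is the central division
algebra over $\Q(\pi)$ with invariants $1/h$ and $(h-1)/h$ at the two places above
$p$, and $0$ elsewhere. This algebra has degree $h$, so $\dim A_0=h$. By
\cite[Thm.\,3.13]{Waterhouse} we may replace $A_0$ by an isogenous variety whose
endomorphism ring $B$ is a maximal order. Take $A=A_0\otimes k$.
\end{proof}

Definition \ref{def:weil} does not prescribe the rank of $H^1(A)$. The next lemma,
which is Hopf's classical argument, makes such an assumption unnecessary.

\begin{lemma}\label{lem:hopf}
Let $H^*$ be a Weil cohomology with coefficients in a local ring $\Lambda$, and
let $A\neq0$ be an abelian variety. Let $i\geqslant1$ be minimal such that
$P=H^i(A)$ is non-zero. Then $P$ is free of rank at most $2\dim A$, and
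$a\mapsto a^*$ is a ring homomorphism $\End(A)^{\mathrm{op}}\to\End_\Lambda(P)$.
\end{lemma}

\begin{proof}
Such an $i$ exists because $H^{2\dim A}(A)\cong\Lambda$. By (W1), (W2) and the
minimality of $i$ we have $H^i(A^s)=\bigoplus_j\mathrm{pr}_j^*P$. Let
$\mu\colon A^s\to A$ be the sum. Restriction to the axes shows that
$\mu^*x=\sum_j\mathrm{pr}_j^*x$ for $x\in P$. For $s=2$ this gives
$(a+b)^*=a^*+b^*$ on $P$.

Now let $x_1,\dots,x_s$ be a basis of $P$. The K\"unneth component of
$\mu^*(x_1\cdots x_s)$ in $P^{\otimes s}$ is
$\sum_{w\in S_s}\pm\,x_{w(1)}\otimes\dots\otimes x_{w(s)}$, which is non-zero.
Hence $H^{si}(A)\neq0$, and so $s\leqslant2\dim A$.
\end{proof}

\subsection{Non-existence over small residue fields}

\begin{proposition}\label{prop:obstruction}
Let $\Lambda$ be a local ring with maximal ideal $\fn$, whose residue field
$\kappa$ has characteristic $p$ and contains no copy of $\Fbar$. If there is a
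Weil cohomology with coefficients in $\Lambda$, then
$p\in\bigcap_{j\geqslant1}\fn^j$.
\end{proposition}

\begin{proof}
Fix $j$. Replacing $\Lambda$ by $\Lambda/\fn^j$, we may assume that $\fn^j=0$,
and we have to show that $p=0$.

Since $\Fbar$ is generated by its subfields of prime power degree, there are a
prime $\ell$, possibly equal to $p$, and a largest integer $c\geqslant0$ such
that $\kappa$ contains a field of degree $\ell^c$ over $\F_p$. Let $h$ be a power
of $\ell$ with $h\geqslant\max(3,2j\ell^c)$. Take $A$ and $B$ as in Lemma
\ref{lem:HT}, and $P$ as in Lemma \ref{lem:hopf}.

As $p^jP=0$, the action of $B^{\mathrm{op}}$ on $P$ extends to
$B^{\mathrm{op}}\otimes\Z_p$. One of the two factors of this ring cuts out a
non-zero direct summand $Q\subset P$. So $Q$ is a non-zero free $\Lambda$-module
of rank at most $2h$, with a $\Lambda$-linear action of an order of the form
\eqref{eq:order}.

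The algebra $C=\F_{p^h}\otimes_{\F_p}\kappa$ is a product of fields of degree
$h/\ell^c$ over $\kappa$. It acts on $\overline Q=Q/\fn Q$, which therefore has
length at most $2\ell^c$ as a $C$-module. By \eqref{eq:order} the subspaces
$\Pi^s\overline Q$ are $C$-submodules, and $\Pi^h\overline Q=0$. So they decrease
strictly until they vanish, and we obtain $\Pi^{2\ell^c}Q\subset\fn Q$. Since
$\Pi$ is $\Lambda$-linear and $h\geqslant2j\ell^c$, it follows that
\[
pQ=\Pi^hQ\subset\fn^jQ=0 .
\]
As $Q$ is free and non-zero, $p=0$ in $\Lambda$.
\end{proof}

The first assertion below is classical, and we include its proof for
completeness. The second shows that the value group of $\cO$ cannot be made
smaller.

\begin{proposition}\label{prop:ramified}
Let $\Lambda$ be the coefficient ring of a Weil cohomology.
\begin{enumerate}
\item The ring $\Lambda$ is not a finite field extension of $\Q_p$.
\item If $\Lambda$ is a valuation ring containing $\Z_p$ with residue field
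$\F_p$, then the valuation of $p$ is divisible by every positive integer in the
value group of $\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases $\Lambda$ is a local $\Z_p$-algebra, so the action of
$B^{\mathrm{op}}$ on $P$ extends to $B^{\mathrm{op}}\otimes\Z_p$. As above, we
obtain for every $h\geqslant3$ a non-zero free $\Lambda$-module $Q$ of rank at
most $2h$ with an action of $\cO_D\otimes_{\Z_p}\Lambda$, where $D$ has degree
$h$.

(i) Suppose that $\Lambda$ is such an extension, and choose $h$ prime to
$[\Lambda:\Q_p]$. Then $D\otimes_{\Q_p}\Lambda$ is a division algebra. So
$\dim_\Lambda Q\geqslant h^2>2h$, a contradiction.

(ii) The ring $C=W(\F_{p^h})\otimes_{\Z_p}\Lambda$ is finite \'etale over
$\Lambda$, and its reduction modulo the maximal ideal of $\Lambda$ is the field
$\F_{p^h}$. Hence $C$ is local, each of its elements is a unit times an element
of $\Lambda$, and $Q$ is free over $C$ of some rank $s\in\{1,2\}$. Let
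$\delta\in C$ be the determinant of a matrix of the semilinear map $\Pi$. From
$\Pi^h=p$ we get $p^s=\delta\,\tau(\delta)\cdots\tau^{h-1}(\delta)$. So $p^s$ is a
unit times the $h$-th power of an element of $\Lambda$. Thus twice the valuation
of $p$ is divisible by every $h\geqslant3$, and the assertion follows because the
value group is torsion-free.
\end{proof}

\subsection{Classification of coefficient rings}

Recall that for $\ell\neq p$ the groups $H^*_{\et}(X,\Z_\ell)/\mathrm{torsion}$
form a Weil cohomology over $\Z_\ell$, once a generator of $\Z_\ell(1)$ is
chosen.

\begin{theorem}\label{thm:local}
Let $\Lambda$ be a complete noetherian local ring whose residue field $\kappa$
has positive characteristic. There is a Weil cohomology with coefficients in
$\Lambda$ if and only if one of the following conditions holds:
\begin{enumerate}
\item $p$ is invertible in $\Lambda$;
\item $p=0$ in $\Lambda$;
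\item $\kappa$ contains a copy of $\Fbar$.
\end{enumerate}
In particular, every field of positive characteristic is the coefficient field of
a Weil cohomology.
\end{theorem}

\begin{proof}
In case (i), $\Lambda$ is a $\Z_\ell$-algebra for a prime $\ell\neq p$, and we use
\'etale cohomology. In case (ii) we use Corollary \ref{cor:Fp}. In case (iii) the
embedding $\Fbar\to\kappa$ lifts to a homomorphism $W(\Fbar)\to\Lambda$, because
$\Lambda$ is complete, and we use Proposition \ref{prop:specialise}.

Conversely, suppose that a Weil cohomology exists and that (i) and (iii) fail.
Then Proposition \ref{prop:obstruction} and Krull's intersection theorem give
(ii).
\end{proof}

\begin{theorem}\label{thm:fg}
Let $\Lambda$ be a non-zero finitely generated $\Z$-algebra of characteristic
$N\geqslant0$. There is a Weil cohomology with coefficients in $\Lambda$ if and
only if $N>0$ and $p^2\nmid N$.
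\end{theorem}

\begin{proof}
If $N>0$ and $p^2\nmid N$, then $\Z/N$ is a product of local rings which satisfy
(i) or (ii) of Theorem \ref{thm:local}. So there is a Weil cohomology over $\Z/N$,
and hence one over $\Lambda$.

If $N=0$, then $\Lambda\otimes\Q$ is a non-zero finitely generated $\Q$-algebra.
It maps to a number field, and so to a finite extension of $\Q_p$. By Proposition
\ref{prop:ramified}\,(i) there is no Weil cohomology over $\Lambda$.

Finally, suppose that $N>0$ and $p^2\mid N$. Choose a maximal ideal $\fn$ such
that the integer $N/p$ is non-zero in $\Lambda_{\fn}$. This element is both
killed by $p$ and divisible by $p$. So $p$ is neither a unit nor zero in
$\Lambda_{\fn}$, and the same holds in its completion. The residue field is
finite. By Theorem \ref{thm:local} there is no Weil cohomology over this
completion, and hence none over $\Lambda$.
\end{proof}

\appendix
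%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Specialisation of crystalline lattices to $W(\Fbar)$}\label{app}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Here we construct the theory used in case (iii) of Theorem \ref{thm:local}. For
$k=\Fbar$ it is crystalline cohomology modulo torsion. For larger $k$ the
varieties need not have good reduction at a given place of $k$, but we shall see
that their crystalline lattices always do.

For a perfect $\F_p$-algebra $R$, a \emph{$W(R)$-lattice} in $W(R)[1/p]^d$ is a
finite projective $W(R)$-submodule $L$ with $L[1/p]=W(R)[1/p]^d$. The next result
is due to Bhatt--Scholze, and strengthens a theorem of Zhu \cite{Zhu}.

\begin{theorem}[{\cite[Thm.\,1.1]{BS}}]\label{thm:BS}
For integers $a\leqslant b$, the functor which sends a perfect $\F_p$-algebra $R$
to the set of $W(R)$-lattices between $p^bW(R)^d$ and $p^aW(R)^d$ is represented
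by the perfection of a projective $\F_p$-scheme.
\end{theorem}

\begin{proposition}\label{prop:specialise}
There is a Weil cohomology for $k$-varieties with coefficients in $W(\Fbar)$,
with the same Betti numbers as crystalline cohomology.
\end{proposition}

\begin{proof}
By Chevalley's extension theorem, the identity of $\Fbar$ extends to a place of
$k$ with values in $\Fbar$. Let $R\subset k$ be its valuation ring. It contains
$\Fbar$ and has residue field $\Fbar$, and it is perfect because $k$ is.

Put $K_0=W(\Fbar)[1/p]$. By the Dieudonn\'e--Manin classification, extension of
scalars is a tensor equivalence from isocrystals over $K_0$ to isocrystals over
$K$. Let $N\mapsto N_0$ be a quasi-inverse. For $(N,M)$ in $\Lat$ put
\[
M_R=M\cap\bigl(N_0\otimes_{K_0}W(R)[1/p]\bigr)\subset N .
\]
This is an additive functor of $(N,M)$.

Choose a basis of $N_0$. Then $M$ is a $k$-point of one of the schemes in Theorem
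\ref{thm:BS}. By the valuative criterion of properness it extends to an
$R$-point. So there is a $W(R)$-lattice $L\subset N_0\otimes_{K_0}W(R)[1/p]$ with
$L\otimes_{W(R)}W=M$. Teichm\"uller expansions show that
$W(R)=W\cap W(R)[1/p]$ in $K$. Since $L$ is projective, it follows that
$L=M\cap L[1/p]=M_R$.

Thus $M_R$ is a $W(R)$-lattice, and it is the only one which extends $M$. This
uniqueness gives $(M\otimes M')_R=M_R\otimes_{W(R)}M'_R$ and $\one_R=W(R)$.
Therefore
\[
M\longmapsto M_R\otimes_{W(R)}W(\Fbar)
\]
is a tensor functor from $\Lat$ to finite free $W(\Fbar)$-modules which preserves
ranks. Lemma \ref{lem:transport} completes the proof.
\end{proof}

\end{document}
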